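\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[The conformal anomaly in the entanglement entropy]{The conformal anomaly in the
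entanglement entropy for the free massless Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the entanglement entropy of the regularised vacuum of massless Dirac fermions in a
large smooth region up to an error which tends to zero. The result holds in every space dimension
$d\ge2$ and for all R\'enyi indices. Below the area law, the expansion contains a conformally
invariant term which does not depend on the ultraviolet cut-off: a logarithm if $d$ is odd, and a
constant in the mutual information if $d$ is even. We compute this term for balls in every dimension
and for all smooth regions in $d=3$. There, the coefficient of the logarithm in the von Neumann
entropy is $-\frac{11}{180}\chi_{\rm E}(\Sigma)-\frac1{80\pi}\int_\Sigma(\lambda_1-\lambda_2)^2$, in
terms of the Euler characteristic and the principal curvatures of the boundary $\Sigma$. This proves
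Solodukhin's formula for the free Dirac field, together with its conjectured R\'enyi version.
\end{abstract}

\maketitle

\section{Introduction}

Entanglement entropies of quasi-free Fermi gases are traces of non-smooth functions of truncated
Wiener--Hopf operators, and their leading growth is well understood. A Fermi surface of codimension
one produces a logarithmically enhanced area law \cite{LSS}, as a consequence of Sobolev's proof
\cite{So} of Widom's conjecture. Bollmann and M\"uller \cite{BM} carried this over to the free Dirac
operator. They also showed that there is no enhancement for the massless vacuum in dimensions
$d\ge2$, where the Fermi surface is a point. Finster, Lottner and Sobolev \cite{FLS} obtained the
coefficient of the resulting area law. It depends on the ultraviolet cut-off.

The massless vacuum is conformally invariant, and quantum field theory predicts that the cut-off
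independent part of its entropy lies $d-1$ orders below the area term. For a smooth region of size
$L$, this part should be a multiple of $\log L$ if $d$ is odd and a constant if $d$ is even
\cite{RT,CHM,CHMY}. In $d=3$, Solodukhin \cite{Sol} proposed a formula which expresses the
coefficient of $\log L$ through the two central charges of the conformal anomaly, the topology of the
boundary and its Willmore energy. The general form for R\'enyi entropies is due to Fursaev
\cite{Fu}. Lee, McGough and Safdi \cite{LMS} conjectured the R\'enyi coefficient of the Willmore term
on the basis of numerical work. For free fields, their conjecture is supported by calculations in
defect conformal field theory \cite{BMMS,BCPRS}. For balls, the predictions follow from a conformal
map to hyperbolic space, whose infinite volume is then regularised \cite{CHM,KPSS}. We do not know of
a rigorous derivation of any of these predictions from the entropy of a regularised state.

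Szeg\H{o} asymptotics with many terms are known for smooth symbols and regular test functions
\cite{Wi,Di,Pf}. For the massless Dirac operator, the closest earlier result is that of Bollmann
\cite{Bo}. It concerns cubes and gives all positive powers of $L$ for entire test functions, as well
as a logarithmic term for polynomials of degree at most three. The extension of such expansions to
entropy functions is raised there as an open problem.

Our main result, Theorem~\ref{main}, establishes the above predictions for the free Dirac field,
regularised as in \cite{BM}. It gives the expansion of every R\'enyi entropy of every smooth region,
including the constant term and with a power-saving error. It also shows that the predicted terms are
independent of the cut-off and conformally invariant. We evaluate them for balls in all dimensions
and for arbitrary smooth regions in $d=3$.

The proof has three parts. Firstly, we expand the trace of the resolvent by differentiating with
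respect to an auxiliary infrared cut-off. The error obtained in this way grows like a power as the
spectral parameter approaches $0$ or $1$, which is where the entropy functions are singular.
Secondly, we reduce this power to an arbitrarily small one. This is the main difficulty. We solve the
half-space problem explicitly by a commutative factorisation of Daniele--Khrapkov type
\cite{Kh,Da}, and then show that the resolvent kernel on a curved boundary satisfies a closed
quadratic equation. This equation controls the dependence on the boundary in the Lipschitz norm, in
the spirit of \cite{CM}. Thirdly, we identify the coefficients. Here we use two ideas from the physics
literature: the map to hyperbolic space \cite{CHM}, and the relation between the Willmore term and
the response of a plane to small displacements \cite{BMMS}.

Section~\ref{sec:prelim} fixes the setting. Section~\ref{sec:main} contains the theorem, followed by
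its proof.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Smooth domains and local functionals}

Throughout, $d\ge2$ and $\jp x:=(1+|x|^2)^{1/2}$. For a Lipschitz function $f$ on $\R^{d-1}$ we set
$\Omega_f:=\{(y',y_d)\in\R^d:y_d>f(y')\}$. The upper half-space is $\HH:=\Omega_0$.

\begin{defn}
An open set $\Lambda\subset\R^d$ is a \emph{smooth domain} if its boundary $\Sigma$ is a non-empty
compact $C^\infty$-hypersurface and $\Lambda$ lies locally on one side of $\Sigma$. Then
$\Lambda^c:=\R^d\setminus\overline\Lambda$ is a smooth domain, too, and exactly one of the two is
bounded. We write $\Lambda_L:=L\Lambda$.

Near $x\in\Sigma$, the set $\Lambda$ agrees with some $\Omega_f$ in Cartesian coordinates centred at
$x$, where $f(0)=0$ and $\nabla f(0)=0$. For $|a|\ge2$ we give $\partial^af(0)$ the weight $|a|-1$. A
\emph{local functional of weight $j$} maps $\Lambda$ to the integral over $\Sigma$ of an
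$O(d-1)$-invariant polynomial in these derivatives which is homogeneous of weight $j$. These
functionals form a finite-dimensional space $\cL_j$.
\end{defn}

\begin{rem}\label{rem:local}
\begin{enumerate}[(a)]
\item Invariance under $y'\mapsto-y'$ forces the number of factors in each monomial to have the
parity of $j$. Hence $F(\Lambda^c)=(-1)^jF(\Lambda)$ for $F\in\cL_j$.
\item Let $d=3$ and let $\lambda_1,\lambda_2$ be the principal curvatures. By the Gauss--Bonnet
theorem, the Euler characteristic $\chi_{\rm E}(\Sigma)$ and
$\int_\Sigma(\lambda_1-\lambda_2)^2\dd S$ form a basis of $\cL_2$.
\end{enumerate}
\end{rem}

A function of $\Lambda$ is called \emph{conformally invariant} if it is unchanged by every M\"obius
transformation of $\R^d\cup\{\infty\}$ which maps $\Sigma$ into $\R^d$. For this purpose, unbounded
smooth domains are taken to contain the point $\infty$.

\subsection{The regularised vacuum}

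Let $n:=2^{\lfloor(d+1)/2\rfloor}$, and let $\alpha_1,\dots,\alpha_d,\beta$ be pairwise
anti-commuting Hermitian $n\times n$-matrices with square one. We write $\Op(a)$ for the Fourier
multiplier with symbol $a$ on $L^2(\R^d)\otimes\C^n$, and use the convention
$\hat u(\xi)=\int\e^{-\ii x\cdot\xi}u(x)\dd x$. The negative spectral projection of the massless
Dirac operator $D:=-\ii\ba\cdot\nabla$ has the symbol
\[
 \Pi(\xi):=\tfrac12\big(1-\ba\cdot\xi/|\xi|\big).
\]
A \emph{cut-off} is a non-increasing function $\varphi\in C^\infty([0,\infty[)$ with $\varphi(0)=1$
which vanishes on $[1,\infty[$. The regularised vacuum is the quasi-free state with one-particle
density
\[
 P_\varphi:=\Op\big(\varphi(|\xi|)\Pi(\xi)\big).
\]
Up to a dilation by $b+1$, the operator $\chi_0^{(b)}(D)$ of \cite{BM} is of this form.

Conjugation with $\beta\,\ba\cdot e$, where $|e|=1$, acts on $\ba\cdot\xi$ as the reflection of $\xi$
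in $e^\perp$. Therefore every Euclidean motion, including reflections, is implemented by a unitary
which commutes with $\Op(a\Pi)$ for all radial scalar $a$. We refer to this as \emph{covariance}.

\subsection{Test functions and entanglement entropy}

For $0<\theta<\pi$ we introduce the lens
$\LL_\theta:=\{\zeta\in\C:|\arg(\zeta/(1-\zeta))|<\theta\}$ around $]0,1[$.

\begin{ass}\label{ass}
The function $h\in C([0,1])$ extends holomorphically to some lens $\LL_\theta$. For every $m\in\N$
there is a finite linear combination $h^\flat$ of functions
\[
 \zeta^{\gamma}(\log\zeta)^{l}\,(1-\zeta)^{\gamma'}(\log(1-\zeta))^{l'},
 \qquad\gamma,\gamma'>0,\quad l,l'\in\N_0,
\]
such that $h-h^\flat=O(|\zeta(1-\zeta)|^m)$ in $\LL_\theta$. In particular, $h(0)=h(1)=0$.
\end{ass}

The assumption holds for the von Neumann function $h_1(t):=-t\log t-(1-t)\log(1-t)$ and for all
R\'enyi functions $h_\alpha(t):=(1-\alpha)^{-1}\log[t^\alpha+(1-t)^\alpha]$, $0<\alpha\ne1$. Indeed,
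$h_\alpha$ is a convergent series in $t$ and $t^\alpha$ near $0$, and similarly near $1$. Partial sums
of the two series can be joined by means of a polynomial which equals $1$ at $0$ and $0$ at $1$ to
high order. The assumption also holds if $h$ is analytic near $[0,1]$ and vanishes at the endpoints.

Writing $1_\Omega$ for multiplication by the indicator function of $\Omega$, we study
\begin{equation}\label{def:S}
 S(h,\Lambda,L):=\tr\big[h(1_{\Lambda_L}P_\varphi1_{\Lambda_L})
 -1_{\Lambda_L}h(P_\varphi)1_{\Lambda_L}\big].
\end{equation}
The operator is trace class, see Lemma~\ref{lem:rep}. For $h=h_\alpha$ this is the R\'enyi
entanglement entropy as defined in \cite{FLS}, and $S(h_\alpha,\Lambda,L)+S(h_\alpha,\Lambda^c,L)$ is
the mutual information between $\Lambda_L$ and its complement. The coefficients below involve
\[
 \tilde h(\omega):=h\Big(\frac1{1+\e^{2\pi\omega}}\Big)\qquad\text{and}\qquad
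 I_d(h):=\frac n{(d-1)!}\int_\R\tilde h(\omega)
 \bigg|\frac{\Gamma(\frac d2+\ii\omega)}{\Gamma(\frac12+\ii\omega)}\bigg|^2\dd\omega .
\]

\section{Main theorem and its proof}\label{sec:main}

\begin{thm}\label{main}
Let $d\ge2$, let $\varphi$ be a cut-off and let $h$ satisfy Assumption~\ref{ass}. There is
$\kappa>0$ such that for every smooth domain $\Lambda\subset\R^d$
\begin{equation}\label{expansion}
 S(h,\Lambda,L)=\sum_{j=0}^{d-2}B_j(h,\Lambda)L^{d-1-j}+\cA(h,\Lambda)\log L+\cC(h,\Lambda)
 +O(L^{-\kappa})
\end{equation}
as $L\to\infty$. The coefficients have the following properties.
\begin{enumerate}[{\upshape(a)}]
\item We have $B_j(h,\cdot)\in\cL_j$ and $\cA(h,\cdot)\in\cL_{d-1}$. The coefficient $\cA$ is
independent of $\varphi$. A change of $\varphi$ alters $\cC(h,\cdot)$ only by an element of
$\cL_{d-1}$.
\item If $d$ is odd, then $\cA(h,\Lambda)$ is conformally invariant. For a ball it equals
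$(-1)^{(d-1)/2}I_d(h)/\pi$.
\item If $d$ is even, then $\cA=0$, and $\cC(h,\Lambda)+\cC(h,\Lambda^c)$ is independent of $\varphi$
and conformally invariant. For a ball it equals $(-1)^{d/2}I_d(h)$.
\item If $d=3$, then
\begin{equation}\label{d=3}
\begin{split}
 \cA(h,\Lambda)={}&-\frac{\chi_{\rm E}(\Sigma)}\pi\int_\R\tilde h(\omega)
 \Big(\omega^2+\frac14\Big)\dd\omega\\
 &-\frac3{8\pi^2}\int_\Sigma(\lambda_1-\lambda_2)^2\dd S\,
 \int_\R\tilde h(\omega)\Big(\omega^2+\frac1{12}\Big)\dd\omega .
\end{split}
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item Expanding $\tilde h_\alpha$ in exponentials gives
\[
 \int_\R\tilde h_\alpha\dd\omega=\frac{\pi(1+\alpha)}{12\alpha},\qquad
 \int_\R\tilde h_\alpha\,\omega^2\dd\omega=\frac{7\pi(1+\alpha)(1+\alpha^2)}{1440\alpha^3}.
\]
Thus, in $d=3$ and for every $\alpha>0$,
\[
 \cA(h_\alpha,\Lambda)=-\frac{(1+\alpha)(7+37\alpha^2)}{1440\alpha^3}\,\chi_{\rm E}(\Sigma)
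 -\frac{(1+\alpha)(7+17\alpha^2)}{3840\pi\alpha^3}\int_\Sigma(\lambda_1-\lambda_2)^2\dd S .
\]
For $\alpha=1$ this is Solodukhin's formula \cite{Sol} with the central charges $a=\frac{11}{360}$
and $c=\frac1{20}$ of the Dirac field. For a ball it gives $-\frac{11}{90}$. For general $\alpha$,
the second coefficient is the one conjectured in \cite{LMS}.
\item For a disc in $d=2$, the constant in the von Neumann mutual information is $-2F$ with
$F=\frac14\log2+\frac{3\zeta(3)}{8\pi^2}$, as predicted in \cite{CHM,KPSS}.
\item For smooth bounded $\overline\Lambda\subset\Lambda'$, the trace studied in \cite{BM} is
$S(h,\Lambda,L)+S(h,\Lambda'\setminus\overline\Lambda,L)-S(h,\Lambda',L)$, with $L$ replaced by
$(b+1)L$. In $d=3$ this combination equals
$2B_0(h,\Lambda)L^2+2\cA(h,\Lambda)\log L+\mathrm{const}+O(L^{-\kappa})$.
\item Independence of the regularisation is asserted within the class of cut-offs defined above. We
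do not treat lattice regularisations.
\end{enumerate}
\end{rem}

The proof is organised as follows. In Section~\ref{sec:res} we reduce \eqref{def:S} to a
one-parameter family of logarithmic test functions. For these, we prove \eqref{expansion} in
Section~\ref{sec:fixed} and obtain bounds which are almost uniform in the parameter in
Section~\ref{sec:uniform}. The coefficients are identified in Sections~\ref{sec:conf}
and~\ref{sec:three}. We return to general test functions in Section~\ref{sec:proof}.

\subsection{Resolvents and determinants}\label{sec:res}

Our spectral parameter is $w\in\C\,\setminus\,]-\infty,0]$. We put
\[
 z:=w-1,\qquad W:=|w|+|w|^{-1},\qquad l_w(t):=\log(1+zt)-t\log w .
\]
A \emph{sector} is a set $\{|\arg w|\le\theta\}$ with $\theta<\pi$. In a sector,
$|1+zt|\ge c\,(1-t+|w|t)$ for $t\in[0,1]$. We write $X\lesssim Y$ if $|X|\le CW^{C'}Y$ in every
sector. Here $C'$ depends only on $d$, the sector and the orders of the derivatives and weights
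involved, while $C$ may also depend on fixed data such as $\varphi$ and $\Lambda$. The exponent
$\kappa>0$ depends on $d$ and the sector and may decrease from line to line.

Fix a non-increasing smooth function $\psi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty[$. For
$0<L\le\infty$ and $0\le\mu<\infty$ set
\[
 A_{L,\mu}:=\Op\big(\varphi(|\xi|/L)\,(1-\psi(|\xi|/\mu))\,\Pi(\xi)\big),
\]
where the respective factor is omitted if $L=\infty$ or $\mu=0$. Note that $A_{L,\mu}=0$ for
$\mu\ge L$. By a dilation, the pair $(A_{L,\mu},\Omega)$ is unitarily equivalent to
$(A_{L/r,\mu/r},r\Omega)$. In particular, $(P_\varphi,\Lambda_L)$ is equivalent to
$(A_{L,0},\Lambda)$.

Let $A$ be one of these operators, $\Omega$ a measurable set, $Q:=1_\Omega$, $Q^c:=1-Q$ and
$N:=1+zA$. Let $R_\Omega$ be the inverse of $QNQ$ on the range of $Q$, extended by zero. Then
$\|R_\Omega\|\lesssim1$, and $R_{\R^d}=N^{-1}$. We define
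\[
 J_\Omega:=R_\Omega-QN^{-1}Q,\qquad G_\Omega:=zA-z^2AR_\Omega A=(1+zAQ)^{-1}zA .
\]
From $R_\Omega=(1+zQA)^{-1}Q=Q(1+zAQ)^{-1}$ one gets
\begin{align}
 R_\Omega-R_{\Omega'}&=(1-zR_\Omega A)(1_\Omega-1_{\Omega'})(1-zAR_{\Omega'}),\label{RR}\\
 G_\Omega-G_{\Omega'}&=-G_\Omega(1_\Omega-1_{\Omega'})G_{\Omega'}.\label{GG}
\end{align}
The Schur complement $\tilde R:=Q^c(N-NR_\Omega N)Q^c$ is the inverse of $Q^cN^{-1}Q^c$, and
\begin{equation}\label{J}
 J_\Omega=zR_\Omega AQ^cN^{-1}Q=-QN^{-1}\tilde RN^{-1}Q .
\end{equation}
For a bounded set $\Omega$ and $0<q\le1$ we have the Schatten--von Neumann bound
\begin{equation}\label{schatten}
 \|1_\Omega\Op(1_{\{|\xi|\le r\}})\|_q^q\le C_{q,\Omega}\,r^d,\qquad r\ge1 .
\end{equation}
For $r=1$ this holds because the operator factors through one with a Schwartz kernel. The general
case follows from the $q$-triangle inequality and a covering by $O(r^d)$ unit balls. Hence $J_\Lambda$
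is trace class if $L<\infty$ and $\Lambda$ is a smooth domain. We may therefore define
\begin{equation}\label{Phi}
 \Phi(w;A,\Lambda):=\tr\big[l_w(QAQ)-Ql_w(A)Q\big]=-\int_1^w\frac{\tr J_\Lambda(w')}{w'-1}\dd w' .
\end{equation}
We abbreviate $\Phi(w,L):=\Phi(w;A_{L,0},\Lambda)$.

\begin{lem}\label{lem:rep}
Let $\Lambda$ be a smooth domain and fix $L<\infty$.
\begin{enumerate}[{\upshape(a)}]
\item In every sector, $\Phi(w,L)=O(W^\delta)$ for all $\delta>0$. If $h$ satisfies
Assumption~\ref{ass} and $0<\vartheta<\theta$, then the operator in \eqref{def:S} is trace class and
\begin{equation}\label{contour}
 S(h,\Lambda,L)=-\frac1{2\pi\ii}\int_{\partial\LL_\vartheta}h'(\zeta)\,\Phi(1-1/\zeta,L)\dd\zeta .
\end{equation}
\item Let $w>0$ and $A=A_{L,\mu}$. If $\Lambda$ is bounded, put $(\tilde Q,\tilde N):=(Q,N)$.
Otherwise put $(\tilde Q,\tilde N):=(Q^c,N^{-1})$. Then
\begin{equation}\label{det}
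 \Phi(w;A,\Lambda)=\log\det(\tilde Q\tilde N\tilde Q)-\tr\big(\tilde Q(\log\tilde N)\tilde Q\big),
\end{equation}
where the determinant is taken on the range of $\tilde Q$. If $\Lambda$ is deformed smoothly with
outward normal velocity $V$, then the derivative of $\Phi(w;A,\Lambda)$ is
\begin{equation}\label{shape}
 \int_\Sigma V(x)\big(\tr_{\C^n}G_\Lambda(x,x)-\mathfrak v\big)\dd S(x),
 \qquad\mathfrak v:=\tr_{\C^n}(\log N)(0,0).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have $\|J_\Lambda\|\le C(1+|w|^{-1})$. By \eqref{J} and \eqref{schatten},
$\|J_\Lambda\|_q\le C_qW^3$ for all $q>0$. Hence
$\|J_\Lambda\|_1\le\|J_\Lambda\|^{1-q}\|J_\Lambda\|_q^q\le C_\delta W^\delta(1+|w|^{-1})$, and
\eqref{Phi} gives the bound on $\Phi$. For $\zeta\in\partial\LL_\vartheta$, the point $w=1-1/\zeta$
has $|\arg w|=\pi-\vartheta$, and $W$ is comparable to $|\zeta(1-\zeta)|^{-1}$. On this contour,
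$h=O(W^{-\gamma})$ and $h'=O(W^{1-\gamma})$ for some $\gamma>0$. By Cauchy's formula, the operator
in \eqref{def:S} is unitarily equivalent to
$(2\pi\ii)^{-1}\int h(\zeta)\zeta^{-1}J_\Lambda\dd\zeta$, and this integral converges in trace norm.
Since $\partial_\zeta\Phi(1-1/\zeta,L)=\zeta^{-1}\tr J_\Lambda$, an integration by parts gives
\eqref{contour}.

(b) For bounded $\Lambda$, \eqref{det} is the definition. The determinant equals
$\det(1+zA^{1/2}QA^{1/2})$, and $A^{1/2}QA^{1/2}$ is an integral over $x\in\Lambda$ of operators of
rank at most $n$ which depend smoothly on $x$. Differentiation gives \eqref{shape}. For unbounded
$\Lambda$, we apply $z\partial_w$ to the right-hand side of \eqref{det} and obtain
\[
 \tr\big[\tilde R(N^{-2}-N^{-1})Q^c+Q^c(1-N^{-1})Q^c\big]
 =\tr\big[\tilde RN^{-1}QN^{-1}Q^c\big]=-\tr J_\Lambda
\]
by \eqref{J}. This proves \eqref{det}. Now apply the bounded case to $\Lambda^c$ and $N^{-1}$. The
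operator which replaces $G$ is $(Q+N^{-1}Q^c)^{-1}(N^{-1}-1)=-G_\Lambda$. As $V$ and $\mathfrak v$
change sign as well, \eqref{shape} follows.
\end{proof}

The next lemma removes the ultraviolet cut-off at a rate whose exponent does not depend on $|w|$. Its
proof adapts the difference-quotient method of Savar\'e \cite{Sa}.

\begin{lem}\label{lem:rate}
Let $\Omega$ be a smooth domain, or $\R^d$, or a set $\Omega_f$. Write $R^{L,\mu}_\Omega$ for the
resolvent belonging to $A_{L,\mu}$. Then, uniformly in $L\ge1$ and $\mu\ge0$,
\[
 \|(R_\Omega^{L,\mu}-R_\Omega^{\infty,\mu})g\|\lesssim L^{-\kappa}\|g\|_{H^1(\R^d)} .
\]
For $\Omega_f$ the constant depends on $f$ only through a bound on $\|\nabla f\|_\infty$.
\end{lem}

\begin{proof}
First let $w>0$, $A=A_{\infty,\mu}$ and $u:=R_\Omega g$. Then $u$ minimises
$\mathcal E(v):=\jp{v,Nv}-2\re\jp{g,v}$ among functions supported in $\Omega$, and
$\mathcal E(v)-\mathcal E(u)\ge W^{-1}\|v-u\|^2$. If $\Omega=\Omega_f$, then $u_y:=u(\cdot-y)$ is
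supported in $\Omega$ for all $y$ in an open cone. As $N$ commutes with translations,
\[
 \|u_y-u\|^2\le2W|\jp{g_{-y}-g,u}|\le2W^2|y|\,\|g\|_{H^1}^2 .
\]
Every vector is a difference of two vectors in the cone of comparable length. Therefore
$\|u\|_{H^{1/4}}\lesssim\|g\|_{H^1}$. For $\Omega=\R^d$ this bound is obvious.

For a smooth domain, take a finite smooth partition of unity whose members $\eta$ are constant near
infinity, such that on the support of $\eta$ the set $\Omega$ agrees with a set $\Omega'$ which is
empty, $\R^d$ or a rotated $\Omega_f$. Then $\eta u=R_{\Omega'}(\eta g+[N,\eta]u)$. The symbol $a$ of
$A$ satisfies $\jp\xi|a(\xi)-a(\xi')|\le C\jp{\xi-\xi'}$. By Schur's test, $[A,\eta]$ maps $L^2$ to
$H^1$, uniformly in $\mu$. So again $\|u\|_{H^{1/4}}\lesssim\|g\|_{H^1}$.

Since $1-\varphi(r)\le Cr^{1/4}$, the resolvent identity gives the claim for $w>0$ with
$\kappa=\frac14$. The difference of the resolvents is holomorphic in $w$ and its norm is
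$\lesssim1$. We multiply it by a large power of $w/(1+w)^2$ and apply the three-lines theorem in the
variable $\log w$, between the positive axis and the edges of a larger sector. This gives the claim in
any sector.
\end{proof}

\subsection{The expansion for a fixed spectral parameter}\label{sec:fixed}

Let $\Lambda$ be a smooth domain. We carry along a weight $\rho^\sigma$, which is needed only in
Section~\ref{sec:conf}. Here $\rho$ is a bounded measurable function on $\R^d$ which is positive off
$\Sigma$. Near $\Sigma$ it is the modulus of a smooth function which vanishes on $\Sigma$ with
non-zero gradient. The exponent ranges over $\mathfrak S:=\{\re\sigma\ge0,\ |\sigma|\le d\}$.

Consider $A=A_{1/\eps,1}$ with $0\le\eps\le1$. Its symbol is smooth and of order zero, uniformly in
$\eps$. Hence $\e^{\ii p\cdot x}R_\Omega\e^{-\ii p\cdot x}$ is norm-smooth in $p\in\R^d$, and the
iterated commutators of $R_\Omega$ with the coordinates have norms $\lesssim1$. It follows that
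\begin{equation}\label{weighted}
 \|\jp{\cdot-y}^mR_\Omega\jp{\cdot-y}^{-m}\|\lesssim1\qquad\text{for all }m\in\mathbb Z,
\end{equation}
uniformly in $y$, $\eps$ and the measurable set $\Omega$. The same holds for $A$.

Let $\Theta_1$ be a radial scalar multiplier with a symbol in $C_c^\infty$ which equals one for
$|\xi|\le2$, and let $\Theta_2:=\Op(\varphi(\eps|\xi|)|\xi|\psi'(|\xi|)\Pi(\xi))$. For a
polynomially bounded function $\chi$ supported in $\Omega$ we define the density
\[
 e_\eps(y;\Omega,\chi):=\tr_{\C^n}\big[\Theta_1(R_\Omega\chi R_\Omega-N^{-1}\chi N^{-1})
 \Theta_2\big](y,y).
\]
It is a finite sum of matrix elements between Schwartz functions centred at $y$. Suppose that
$(\Omega,\chi)$ and $(\Omega',\chi')$ agree in the ball of radius $r$ about $y$, and that
$|\chi|,|\chi'|\le c_0\jp{\cdot-y}^d$. Then \eqref{RR} and \eqref{weighted} give, for all $m$,
\begin{equation}\label{locality}
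 e_\eps(y;\Omega,\chi)-e_\eps(y;\Omega',\chi')\lesssim c_0\jp r^{-m},\qquad
 e_\eps(y;\Omega,\chi)\lesssim c_0\jp{\dist(y,\partial\Omega)}^{-m}.
\end{equation}
The second bound follows from the first, because $e_\eps$ vanishes for $\Omega=\R^d$ and for
$\Omega=\emptyset$.

For $1\le L\le\infty$ and finite $0<\mu\le L$ we put
\[
 g(L,\mu):=\mu^{-\sigma}\int_{\R^d}e_{\mu/L}(y;\Lambda_\mu,\chi^{(\mu)})\dd y,\qquad
 \chi^{(\mu)}:=1_{\Lambda_\mu}\big(\mu\rho(\cdot/\mu)\big)^\sigma .
\]
Let $L<\infty$. By \eqref{J} and \eqref{schatten}, the operator $J_\Lambda^{L,\mu}$ is continuous in
trace norm for $\mu\ge0$ and continuously differentiable for $\mu>0$. With
$\dot A:=\mu\partial_\mu A_{L,\mu}$ we have
\[
 -\mu\partial_\mu J_\Lambda^{L,\mu}=z\big(R_\Lambda\dot AR_\Lambda-QN^{-1}\dot AN^{-1}Q\big).
\]
After a dilation by $\mu$, the operator $\dot A$ becomes $\Theta_2\Theta_1$. Hence
$-\mu\partial_\mu\tr(\rho^\sigma J_\Lambda^{L,\mu})=zg(L,\mu)$. For a weight of bounded support this
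is cyclicity of the trace, and the general case follows from \eqref{locality} by dominated
convergence. Thus
\begin{equation}\label{scales}
 \tr\big(\rho^\sigma J_\Lambda^{L,0}\big)=z\int_0^Lg(L,\mu)\frac{\dd\mu}\mu .
\end{equation}

\begin{lem}\label{lem:scale}
There are coefficients $b_j(\eps,\sigma)\lesssim1$, $0\le j\le d-1$, such that, uniformly in
$\sigma\in\mathfrak S$,
\begin{gather}
 g(L,\mu)\lesssim\mu^{d/2}\qquad\text{for }\mu\le1,\label{g-small}\\
 \tilde g(L,\mu):=g(L,\mu)-\sum_{j=0}^{d-1}\mu^{d-1-j-\sigma}b_j(\mu/L,\sigma)\lesssim\mu^{-1}
 \qquad\text{for }\mu\ge1,\label{g-large}\\
 g(L,\mu)-g(\infty,\mu)\lesssim L^{-\kappa}\jp\mu^{d+1},\qquad
 b_j(\eps,\sigma)-b_j(0,\sigma)\lesssim\eps^\kappa.\label{g-rate}
\end{gather}
All these functions are holomorphic in $w$, continuous in $\sigma\in\mathfrak S$ and holomorphic in
the interior of $\mathfrak S$. As a function of $\Lambda$, $b_j(\eps,0)$ belongs to $\cL_j$. Replacing
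$\Lambda$ by $\Lambda^c$, with the same $\rho$, multiplies $b_j(\eps,\sigma)$ by $(-1)^j$.
\end{lem}

\begin{proof}
For $\mu\le1$ the set $\Lambda_\mu$ agrees with $\emptyset$ or $\R^d$ outside a ball of radius $C\mu$
about the origin. On this ball, a Schwartz function centred at $y$ has $L^2$-norm
$O(\mu^{d/2}\jp y^{-m})$. As $\mu^{-\sigma}\chi^{(\mu)}$ is bounded, \eqref{RR} gives
\eqref{g-small}.

\emph{The local model.} Fix $x\in\Sigma$ and adapted coordinates. Near the origin,
$\Lambda=\Omega_f$ and $\rho(y)=|y_d-f(y')|\varpi(y)$ with a smooth $\varpi>0$. We extend $f$ and
$\varpi$ so that $f$ and $\log\varpi$ lie in $C_c^\infty$, with bounds uniform in $x$. For $|t|\le1$
set
\[
 f_t(y'):=t^{-1}f(ty'),\qquad
 \chi_t(y):=1_{\Omega_{f_t}}(y)\big((y_d-f_t(y'))\varpi(ty)\big)^\sigma,
\]
where $f_0:=0$, and
\[
 E_x(t):=\int_\R e_\eps\big((0,r);\Omega_{f_t},\chi_t\big)\det\big(1-rt\nabla^2f(0)\big)\dd r .
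\]
For $t=1/\mu$ this model agrees with $(\Lambda_\mu,\chi^{(\mu)})$ in a ball of radius $c\mu$. Normal
coordinates around $\mu\Sigma$ and \eqref{locality} therefore give
\begin{equation}\label{tube}
 \mu^\sigma g(L,\mu)-\mu^{d-1}\int_\Sigma E_x(1/\mu)\dd S(x)\lesssim\mu^{-1},\qquad\eps=\mu/L .
\end{equation}

\emph{Smoothness in $t$.} The unitary $(U_tu)(y):=u(y',y_d+f_t(y'))$ preserves the polynomially
weighted $L^2$-spaces and transforms $1_{\Omega_{f_t}}$ into $1_\HH$. It transforms $\chi_t$ into
$1_\HH\,y_d^\sigma$ times a function which is smooth in $t$, with polynomially bounded derivatives.
The $t$-derivatives of $U_tAU_t^*$ are finite sums of terms
\[
 U_t\big[g_1\partial_d,[\dots,[g_m\partial_d,A]\dots]\big]U_t^*,\qquad g_i=\partial_t^{j_i}f_t .
\]
The commutator has the kernel $\prod_i(g_i(y')-g_i(\tilde y'))\,(\partial_d^mA)(y,\tilde y)$, and all
derivatives of $g_i$ are $O(\jp{y'}^{j_i+1})$. Extracting a factor $y'-\tilde y'$ from each
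difference shows that it is a pseudo-differential operator of order zero with a polynomially bounded
amplitude. It is thus bounded between weighted $L^2$-spaces, with a fixed loss of weight.

By the resolvent identity and \eqref{weighted}, the integrand of $E_x$ is smooth in $t$, and each
$t$-derivative is $\lesssim\jp r^C$. The integrand itself decays faster than any power of $r$ by
\eqref{locality}. Interpolation between derivatives in $t$ shows that its $t$-derivatives do so, too.
Hence $E_x^{(j)}(t)\lesssim1$ for all $j$. We define
\[
 b_j(\eps,\sigma):=\frac1{j!}\int_\Sigma E_x^{(j)}(0)\dd S(x).
\]
Then \eqref{g-large} follows from \eqref{tube} and Taylor's formula.

\emph{Structure of the coefficients.} At $t=0$, the functions $g_i$ are multiples of the homogeneous
Taylor polynomials of $f$. For $\sigma=0$, $E_x^{(j)}(0)$ is therefore a polynomial in the
$\partial^af(0)$. It is $O(d-1)$-invariant by covariance, and it has weight $j$ because
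$(f_{t'})_t=f_{t't}$. The reflection $y\mapsto-y$ maps the model for $\Lambda^c$ at $t$, including its
weight, to the model for $\Lambda$ at $-t$. So passing to $\Lambda^c$ replaces $E_x(t)$ by $E_x(-t)$.
The dependence on $w$ and $\sigma$ follows by dominated convergence.

\emph{Rates.} The symbol of $\Theta_2$ changes by $O(\eps)$ when $\eps$ is replaced by $0$. Together
with Lemma~\ref{lem:rate}, also applied to adjoints, this shows that the integrands of $g(L,\mu)$ and
$g(\infty,\mu)$ differ by $\lesssim L^{-\kappa}\jp\mu$. Taking the geometric mean with the second
bound in \eqref{locality} and integrating gives the first part of \eqref{g-rate}. In the same way,
$E_x(t)$ differs from its value at $\eps=0$ by $\lesssim\eps^\kappa$, uniformly in $|t|\le1$.
Interpolation with the bounds on higher $t$-derivatives gives the second part.
\end{proof}

\begin{lem}\label{lem:fixed}
There are coefficients $B_j(w),\cA(w),\cC(w)\lesssim1$, holomorphic in $w$ and vanishing at $w=1$,
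such that for $L\ge1$
\begin{equation}\label{fixed}
 \mathcal R(w,L):=\Phi(w,L)-\sum_{j=0}^{d-2}B_j(w)L^{d-1-j}-\cA(w)\log L-\cC(w)\lesssim L^{-\kappa}.
\end{equation}
They have the properties in Theorem~\ref{main}{\upshape(a)}. Moreover, for fixed $w$ and $0<\mu<1$,
the function $\Phi(w;A_{1,\mu},\Lambda_L)$ is a polynomial in $L$ up to $O(1/L)$. Its constant term
$\cC_\mu(w)$ lies in $\cL_{d-1}$, and
\begin{equation}\label{Cmu}
 \cC_\mu(w)=\cA(w)\log(1/\mu)+O(1)\qquad\text{as }\mu\to0 .
\end{equation}
\end{lem}

\begin{proof}
Define
\begin{equation}\label{Z0}
 Z_0(\sigma):=\int_0^1g(\infty,\mu)\frac{\dd\mu}\mu+\int_1^\infty\tilde g(\infty,\mu)\frac{\dd\mu}\mu
 +\sum_{j=0}^{d-2}\frac{b_j(0,\sigma)}{\sigma-(d-1-j)} .
\end{equation}
By \eqref{Phi} and \eqref{scales}, $-\partial_w\Phi(w,L)=\int_0^Lg(L,\mu)\dd\mu/\mu$ with $\sigma=0$.
We insert \eqref{g-large} for $\mu\ge1$. Lemma~\ref{lem:scale} gives
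\[
 \tilde g(L,\mu)-\tilde g(\infty,\mu)\lesssim\min\{\mu^{-1},L^{-\kappa}\mu^{d+1}\},\qquad
 g(L,\mu)-g(\infty,\mu)\lesssim\min\{\mu^{d/2},L^{-\kappa}\}
\]
for $\mu\ge1$ and $\mu\le1$, respectively. So the integrals of these two functions converge at a
power rate to those in \eqref{Z0}. In the terms with $b_j$ we substitute $\eps=\mu/L$ and use
\eqref{g-rate} on $[0,1/L]$. The result is the $w$-derivative of \eqref{fixed}, with
\begin{equation}\label{coeffs}
\begin{gathered}
 -\partial_wB_j=\int_0^1\eps^{d-2-j}b_j(\eps,0)\dd\eps,\qquad-\partial_w\cA=b_{d-1}(0,0),\\
 -\partial_w\cC=Z_0(0)+\int_0^1\big(b_{d-1}(\eps,0)-b_{d-1}(0,0)\big)\frac{\dd\eps}\eps .
\end{gathered}
\end{equation}
We integrate from $1$ to $w$ within the sector. Since $Z_0$ and $b_{d-1}(0,0)$ do not involve
$\varphi$, the stated properties follow. Finally, the same argument gives
\[
 -\partial_w\Phi(w;A_{L,\mu L},\Lambda)=\int_{\mu L}^Lg(L,\mu')\frac{\dd\mu'}{\mu'}
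 =\sum_{j=0}^{d-1}L^{d-1-j}\int_\mu^1\eps^{d-2-j}b_j(\eps,0)\dd\eps+O(1/L).
\]
Together with \eqref{g-rate} this implies the last assertions.
\end{proof}

\subsection{Uniformity in the spectral parameter}\label{sec:uniform}

In this section $w>0$, and constants $C,c$ do not depend on $w$, $\mu$ or $L$ unless we say
otherwise. We work with $A=A_{1,\mu}$, where $0<\mu\le\frac12$. Its symbol is $a=\phi(|\xi|)\Pi$ with
$\phi(r):=\varphi(r)(1-\psi(r/\mu))$. We put $\ell(\xi):=\log(1+z\phi(|\xi|))$, so that
$1+za=\e^{\ell\Pi}$.

We claim that for all multi-indices $b$ and all $\delta>0$
\begin{equation}\label{ell}
 |\partial^b\ell(\xi)|\le C_{b,\delta}W^\delta(|\xi|+\mu)^{-|b|}.
\end{equation}
This is where monotonicity of the cut-off enters. Let $u:\R\to[0,1]$ be monotone with bounded
derivatives. Every point $x$ is an endpoint of an interval of any prescribed length $r$ on which
$0\le u\le u(x)$. Taylor's formula gives $|u^{(j)}(x)|\le C_m(u(x)r^{-j}+r^{m-j})$ for $m>j$, and
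hence $|u^{(j)}|\le C_mu^{1-j/m}$. We apply this to $\varphi$, $1-\varphi$, $\psi$ and $1-\psi$ as
functions of $\log r$. Since $1-\phi\ge\max\{1-\varphi,\psi(\cdot/\mu)\}$, we obtain
$|(r\partial_r)^j\phi|\le C\min\{\phi,1-\phi\}^{1-\delta}$ for $j\ge1$. Therefore
$|z(r\partial_r)^j\phi|\le CW^\delta(1-\phi+w\phi)$. As $\ell$ vanishes for $|\xi|\le\mu$,
\eqref{ell} follows.

We start with the half-space. Write $\xi=(k,\xi_d)$ and $\ba'=(\alpha_1,\dots,\alpha_{d-1})$, and
define
\[
 K(x):=G_\HH\big((x,0),0\big),\quad x\in\R^{d-1},\qquad
 p(k):=\int_\R\ell\,\frac{\dd\xi_d}{2\pi},\qquad q(k):=\int_\R\frac\ell{|\xi|}\,\frac{\dd\xi_d}{2\pi}.
\]

\begin{lem}\label{lem:flat}
The Fourier transform of $K$ is
\begin{equation}\label{Khat}
 \hat K(k)=\tfrac12\,p(k)+\tfrac\ii2\,\alpha_d\big(1-\e^{-\ii q(k)\alpha_d}\big)\,\ba'\cdot k .
\end{equation}
Let $m\in\N$ and $\nu(x):=\jp x^{-d}\jp{\mu x}^{-m}$. There is $M=M(w,\mu,m)\ge\log(2/\mu)$, with
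$M\le C_{m,\delta}(W/\mu)^\delta$ for every $\delta>0$, such that for $0\le j\le d$,
$x\in\R^{d-1}$ and $Y\in\R^d$
\begin{equation}\label{flatbounds}
 |(x\cdot\nabla)^jK(x)|\le M\nu(x),\qquad|G_\HH(0,Y)|\le MW^2\jp{\mu Y}^{-m}.
\end{equation}
\end{lem}

\begin{proof}
Fix $k$. Split a function $u\in C_c^\infty$ of $\xi_d$ as $u=u_++u_-$, where $u_\pm$ is the Fourier
transform of $1_{\{\pm x_d>0\}}\check u$. Then $(\xi_du)_\pm=\xi_du_\pm\pm\ii\check u(0)$, and
$u_+=\check u(0)/(\ii\xi_d)+O(\xi_d^{-2})$ at infinity. Hence
\[
 F_\pm:=(\ell\Pi)_\pm\pm\tfrac\ii2q\alpha_d=\tfrac12\ell_\pm-\tfrac12(\ell/|\xi|)_\pm\,\ba\cdot\xi .
\]
The second expression shows that $F_+$ and $F_-$ commute, so $1+za=\e^{F_-}\e^{F_+}$. Put
\[
 X_0:=-\tfrac\ii2q\alpha_d,\qquad T:=\e^{-F_+}\e^{-X_0},\qquad\hat v:=zaT .
\]
The first expression for $F_\pm$ shows that $T-1$ is the Fourier transform of an integrable function
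supported in $x_d\ge0$. Likewise, $T-1+\hat v=\e^{F_-}\e^{-X_0}-1$ is the transform of one supported
in $x_d\le0$. Therefore $1-T$ is the transform of $1_\HH v$, which means that
$(1+zA1_\HH)v=zA\delta_0$. Thus $\hat v$ is the Fourier transform of $G_\HH(\cdot,0)$, and
\[
 T=1-\hat K(k)/(\ii\xi_d)+O(\xi_d^{-2})\qquad\text{as }\xi_d\to\infty .
\]
On the other hand, $-F_+=X_0-(p-q\,\ba'\cdot k)/(2\ii\xi_d)+O(\xi_d^{-2})$. Duhamel's formula gives
\[
 \hat K=\frac12\int_0^1\e^{\tau X_0}(p-q\,\ba'\cdot k)\e^{-\tau X_0}\dd\tau
 =\frac p2-\frac q2\int_0^1\e^{-\ii\tau q\alpha_d}\dd\tau\;\ba'\cdot k ,
\]
which is \eqref{Khat}.

By \eqref{ell}, we have for $|b|\ge1$
\begin{equation}\label{pq}
 |\partial^bq|\le CW^\delta(|k|+\mu)^{-|b|},\qquad|\partial^bp|\le CW^\delta(|k|+\mu)^{1-|b|},
\end{equation}
with an additional factor $\log(2/\mu)$ in the second bound if $|b|=1$. Since $q$ is real,
$\e^{-\ii q\alpha_d}$ is unitary. So $|\hat K|\le CW^\delta$ and
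$|\partial^b\nabla\hat K|\le C(W/\mu)^\delta(|k|+\mu)^{-|b|}$ for all $b$, and $\hat K$ vanishes for
$|k|\ge1$. A dyadic decomposition of $\nabla\hat K$ yields
\[
 |x|\,|K(x)|\le C(W/\mu)^\delta\sum_{\mu\le2^{-i}\le1}2^{-i(d-1)}\jp{2^{-i}x}^{-m-d}
 \le C(W/\mu)^\delta|x|^{1-d}\jp{\mu x}^{-m}.
\]
The operator $k\cdot\nabla_k$ preserves the bounds on $\hat K$. This proves the first part of
\eqref{flatbounds}.

If $u$ is supported in $[-1,1]$, then
$\|u_+\|_\infty\le C(\|u\|_\infty\log(2/\mu)+\mu\|u'\|_\infty)$. Hence
$|\partial^bF_+|\le C(W/\mu)^\delta\mu^{-|b|}$. The Hermitian part of $F_+$ is $\ell\Pi/2$, so
$\|\e^{-\tau F_+}\|\le W^{\tau/2}$ for $\tau\ge0$. Duhamel's formula now gives
$|\partial^b\hat v|\le CW^{3/2}(W/\mu)^\delta\mu^{-|b|}$. As $\hat v$ is supported in the unit ball
and $G_\HH$ is self-adjoint, the second part follows.
\end{proof}

For a Lipschitz function $f$ and $x,y\in\R^{d-1}$ we consider the kernel on the boundary,
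\[
 K_f(x,y):=G_{\Omega_f}\big((x,f(x)),(y,f(y))\big).
\]
It does not change if a constant is added to $f$. By \eqref{weighted} and a dilation, the kernel
$G_\Omega(X,Y)$ and all its derivatives decay faster than any power of $|X-Y|$. This is uniform in
$\Omega$, but \emph{with constants depending on $w$ and $\mu$}. For Lipschitz $g$, \eqref{GG} then
gives
\begin{equation}\label{var}
 \partial_\tau G_{\Omega_{f+\tau g}}(X,Y)\big|_{\tau=0}
 =\int_{\R^{d-1}}G_{\Omega_f}\big(X,(u,f(u))\big)\,g(u)\,G_{\Omega_f}\big((u,f(u)),Y\big)\dd u .
\end{equation}
We normalise $g(x)=0$ and iterate this formula. It follows that $f\mapsto K_f(x,y)$ is smooth with
respect to the seminorm $\|\nabla f\|_\infty$. Its derivatives $\mathrm D^jK_f(x,y)$ decay faster
than any power of $|x-y|$, uniformly for $\|\nabla f\|_\infty\le1$, again with constants depending on
$w$ and $\mu$. The next lemma replaces these constants by powers of $M$.

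\begin{lem}\label{lem:lip}
Let $m$, $M$ and $\nu$ be as in Lemma~\ref{lem:flat}. There are $c,C>0$, and $C_1$ depending only on
$d$, such that $\|\nabla f\|_\infty\le cM^{-2}$ implies
\[
 \|\mathrm D^jK_f(x,y)\|\le CM^{C_1}\nu(x-y),\qquad
 |G_{\Omega_f}(X,Y)|\le2MW^2\jp{\mu(X-Y)}^{1-m}
\]
for all $0\le j\le d$, $x,y\in\R^{d-1}$, $X\in\partial\Omega_f$ and $Y\in\R^d$.
\end{lem}

\begin{proof}
Fix $x$ and $y$. Let $f^0$ be the affine function which agrees with $f$ at $x$ and $y$ and whose
gradient is parallel to $x-y$. If $x=y$, let $f^0$ be the constant $f(x)$. For $0\le\tau\le1$ put
$f^\tau:=(1-\tau)f^0+\tau f$. The map $f\mapsto f^\tau$ is linear and does not increase the Lipschitz
constant. All graphs of the $f^\tau$ pass through the same two points above $x$ and $y$. Hence
\eqref{var} gives the closed equation
\begin{equation}\label{closed}
 K_f(x,y)=K_{f^0}(x,y)+\int_0^1\!\!\int_{\R^{d-1}}K_{f^\tau}(x,u)\,(f-f^0)(u)\,K_{f^\tau}(u,y)
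 \dd u\dd\tau .
\end{equation}
By covariance, $K_{f^0}(x,y)=UK(\jp{\nabla f^0}(x-y))U^*$ with a unitary matrix $U$ which depends
smoothly on $\nabla f^0$. By \eqref{flatbounds}, this term and its first $d$ derivatives in $f$ are
bounded by $CM\nu(x-y)$. Moreover,
$|(f-f^0)(u)|\le2\|\nabla f\|_\infty\min\{|u-x|,|u-y|\}$, and
\[
 \int\nu(x-u)\min\{|u-x|,|u-y|\}\,\nu(u-y)\dd u\le C\nu(x-y)\int|u|\nu(u)\dd u\le CM\nu(x-y).
\]
Here we used that the larger of $|u-x|$ and $|u-y|$ is at least $|x-y|/2$, and that
$M\ge\log(2/\mu)$.

For $r\le1$ let $M_j(r)$ be the supremum of $\|\mathrm D^jK_f(x,y)\|/\nu(x-y)$ over all $x,y$ and
$\|\nabla f\|_\infty\le r$. By the remarks before the lemma, these numbers are finite and $M_0$ is
continuous. Equation \eqref{closed} gives
\[
 M_0(r)\le C_0M+C_0\,rM\,M_0(r)^2
\]
with some $C_0\ge1$, and $M_0(0)\le M$. If $c<(2C_0)^{-2}$, then $M_0$ cannot take the value $2C_0M$
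on $[0,cM^{-2}]$. So $M_0\le2C_0M$ there. Differentiating \eqref{closed} $j$ times gives
\[
 M_j\le CM+CrM\sum_{i=0}^jM_iM_{j-i}+CM\sum_{i=0}^{j-1}M_iM_{j-1-i}.
\]
For small $c$, the terms containing $M_j$ can be absorbed on the left. The first claim follows by
induction on $j$.

Let $M'$ be the supremum of $|G_{\Omega_f}(X,Y)|\jp{\mu(X-Y)}^{m-1}$ over the $f$, $X=(x,f(x))$ and
$Y$ in the statement. It is finite. We apply \eqref{var} along the path $(1-\tau)f(x)+\tau f$ and use
\eqref{flatbounds} at $\tau=0$. This gives
\[
 M'\le MW^2+CcM^{-1}M'\int|u|\nu(u)\jp{\mu u}^{m-1}\dd u\le MW^2+CcM'.
\]
For small $c$ the second claim follows.
\end{proof}

\begin{lem}\label{lem:uniform}
Let $\Lambda$ be a smooth domain and $\delta>0$. For every $w>0$ there is a polynomial $\mathsf P_w$
such that
\[
 |\Phi(w,L)-\mathsf P_w(L)|\le C_\delta(WL)^\delta\qquad\text{for all }L\ge1 .
\]
\end{lem}

\begin{proof}
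\emph{The infrared cut-off.} Put $\Phi_\mu(L):=\Phi(w;A_{1,\mu},\Lambda_L)$ and let $1/L\le\mu\le1$.
The two operators $\tilde N$ in \eqref{det} which belong to $A_{1,0}$ and $A_{1,\mu}$ are bounded
below by $1/W$. Their difference has a sign, and its modulus is at most $W\Op(1_{\{|\xi|\le2\mu\}})$.
So the logarithms of the determinants differ by at most
\[
 \tr\log\big(1+W^2\tilde Q\Op(1_{\{|\xi|\le2\mu\}})\tilde Q\big).
\]
The second terms in \eqref{det} differ by at most $C(\mu L)^d\log W$. From
$\log(1+x)\le C_\delta x^{\delta/2}$ and \eqref{schatten} we get
\begin{equation}\label{IR}
 |\Phi(w,L)-\Phi_\mu(L)|\le CW^\delta(\mu L)^d,\qquad|\Phi(w,L)|\le CW^\delta L^d,
\end{equation}
where the second bound is the case $\mu=1$.

\emph{A dyadic window.} Let $L_0\ge1$, $\Xi:=(WL_0)^\delta$ and $\mu:=\Xi^2/L_0$. We claim that on
$[L_0,4L_0]$ the function $\Phi(w,\cdot)$ differs from a polynomial of degree at most $d$ by no more
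than $C\Xi^{C_2}$. Here and below, $C_2$ denotes exponents which depend only on $d$. If
$\mu>\frac12$, or if $\Xi$ is below a given constant, this follows from the second bound in
\eqref{IR}. So let $\mu\le\frac12$ and let $\Xi$ be large. By the first bound in \eqref{IR} it
suffices to treat $\Phi_\mu$. By \eqref{shape},
\[
 \partial_L\Phi_\mu(L)=L^{d-1}\int_\Sigma x\cdot n_\Sigma(x)\,
 \big(\tr_{\C^n}G_{\Lambda_L}(Lx,Lx)-\mathfrak v\big)\dd S(x),
\]
where $n_\Sigma$ is the outward normal. It is therefore enough to show that
$\tr_{\C^n}G_{\Lambda_L}(Lx,Lx)$ is a polynomial of degree at most $d-1$ in $t:=1/L$, up to an error
$C\Xi^{C_2}L_0^{-d}$.

Fix $x\in\Sigma$, and take adapted coordinates and $f_t$ as in the proof of Lemma~\ref{lem:scale}.
Let $\eta\in C_c^\infty(\R^{d-1})$ equal one on the unit ball, and define $I\in\N_0$ by
$2^I\le L_0/\Xi<2^{I+1}$. Put $f_{i,t}:=\eta(2^{-i}\cdot)f_t$ for $0\le i\le I$ and $f_{-1,t}:=0$.
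For $0\le t\le1/L_0$ we have
\begin{equation}\label{fit}
 \|\nabla f_{i,t}\|_\infty\le C/\Xi,\qquad\|\nabla\partial_t^jf_{i,t}\|_\infty\le C2^{ij},\qquad
 \|\partial_t^jf_{i,t}\|_\infty\le C2^{i(j+1)}.
\end{equation}
We fix a large $m$, depending on $\delta$ and $d$. Since $W/\mu\le WL_0$, we have $M\le C\Xi^{1/3}$.
So for large $\Xi$, Lemma~\ref{lem:lip} applies to all convex combinations of the $f_{i,t}$.

The sets $\Lambda_L$ and $\Omega_{f_{I,t}}$ agree in the ball of radius $2^I$ about the origin, and
$\mu2^I\ge\Xi/2$. Also, $\|G_{\Lambda_L}(\cdot,0)\|_{L^2}\le CW^3$. By \eqref{GG} and the second
bound in Lemma~\ref{lem:lip},
\[
 |G_{\Lambda_L}(0,0)-K_{f_{I,t}}(0,0)|\le CMW^5\mu^{-d/2}\,\Xi^{d/2+1-m}\le CL_0^{-d},
\]
provided $m$ is large enough. Next, put $g_{i,t}:=f_{i,t}-f_{i-1,t}$. By \eqref{var},
\[
 K_{f_{I,t}}(0,0)=K(0)+\sum_{i=0}^I\int_0^1\!\!\int
 K_{f_{i-1,t}+\tau g_{i,t}}(0,u)\,g_{i,t}(u)\,K_{f_{i-1,t}+\tau g_{i,t}}(u,0)\dd u\dd\tau .
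\]
On the support of $g_{i,t}$, $\jp u$ is comparable to $2^i$. By Lemma~\ref{lem:lip}, \eqref{fit} and
the chain rule, the $d$-th $t$-derivative of the $i$-th summand is at most
\[
 C\Xi^{C_2}\cdot2^{i(d+1)}\cdot2^{-2id}\cdot2^{i(d-1)}=C\Xi^{C_2}.
\]
The three powers of $2^i$ come from \eqref{fit}, from the two kernels and from the volume of the
support. There are $I+1\le C\Xi$ summands. Taylor's formula at $t=0$ now proves the claim.

\emph{Joining the windows.} As $\delta$ was arbitrary, there are polynomials $\mathsf P^{(i)}$ of
degree at most $d$ which approximate $\Phi(w,\cdot)$ on $[2^i,2^{i+2}]$ up to $C(W2^i)^\delta$. We may
assume $\delta<1$. Consecutive windows overlap, so the coefficients of $L^j$ in $\mathsf P^{(i+1)}$
and $\mathsf P^{(i)}$ differ by at most $C(W2^i)^\delta2^{-ij}$. For $j\ge1$ they converge as
$i\to\infty$, with an error of the same order. The constant term of $\mathsf P^{(i)}$ differs from
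that of $\mathsf P^{(0)}$ by at most $C(W2^i)^\delta$. We take for $\mathsf P_w$ the polynomial with
these limits as coefficients and with constant term $\mathsf P^{(0)}(0)$.
\end{proof}

\begin{lem}\label{lem:edge}
For every $\gamma>0$ there are $C,\kappa'>0$ such that the quantities in \eqref{fixed} satisfy
\[
 |B_j(w)|+|\cA(w)|+|\cC(w)|\le CW^\gamma,\qquad|\mathcal R(w,L)|\le CW^\gamma L^{-\kappa'}
\]
for all $w>0$ and $L\ge1$.
\end{lem}

\begin{proof}
Let $0<\delta<1$. Letting $L\to\infty$ in Lemmas~\ref{lem:fixed} and~\ref{lem:uniform} shows that
$\mathsf P_w(L)-\mathsf P_w(0)=\sum_jB_j(w)L^{d-1-j}$. By \eqref{IR}, $\mathsf P_w=O(W^\delta)$ on
$[1,2]$, so all its coefficients are $O(W^\delta)$. Consequently,
\[
 |\cA(w)\log L+\cC(w)+\mathcal R(w,L)|\le C_\delta(WL)^\delta .
\]
By \eqref{fixed}, $|\mathcal R|\le CW^{C'}L^{-\kappa}$, where $C'$ and $\kappa$ do not depend on
$\delta$. We evaluate the last display at $L=W^{C'/\kappa}$ and at twice this value. Since $\delta$ is
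arbitrary, $\cA(w)$ and $\cC(w)$ are $O(W^\delta)$ for every $\delta>0$. Hence
\[
 |\mathcal R(w,L)|\le C_\delta\min\{(WL)^\delta,W^{C'}L^{-\kappa}\}
 \le C_\delta W^{\delta+\tau C'}L^{\delta-\tau\kappa}
\]
for all $\delta>0$ and $0<\tau<1$. Choose first $\tau$ and then $\delta$ small.
\end{proof}

\subsection{Conformal invariance and the case of a ball}\label{sec:conf}

\begin{lem}\label{lem:conf}
The coefficients $\cA(w)$ and $\cC(w)$ have the properties in Theorem~\ref{main}{\upshape(b)} and
{\upshape(c)} with $h=l_w$.
\end{lem}

\begin{proof}
By holomorphy it suffices to consider $w>0$, $w\ne1$.

\emph{A formula without cut-off.} Let $d-1<\sigma\le d$. The symbol of $N^{-1}$ for $A=A_{L,0}$ has
derivatives $O(|\xi|^{-|b|})$, uniformly in $L$. Off the diagonal, its kernel is therefore bounded by
$C|x-y|^{-d}$ and converges pointwise as $L\to\infty$. Since
\[
 \int_\Lambda\int_{\Lambda^c}\rho(x)^\sigma|x-y|^{-2d}\dd y\dd x<\infty,
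\]
the operator $\rho^{\sigma/2}QN^{-1}Q^c$ converges in Hilbert--Schmidt norm. The operator $\tilde R$
converges strongly. By the second formula in \eqref{J}, the left-hand side of \eqref{scales} tends to
$\tr(\rho^{\sigma/2}J_\Lambda^{\infty,0}\rho^{\sigma/2})$, and $J_\Lambda^{\infty,0}$ has a
continuous kernel on $\Lambda\times\Lambda$.

As $\Op(\Pi)$ is a projection, $J_\Lambda^{\infty,0}=-z(\partial_wl_w)(T_\Lambda)$ with
$T_\Lambda:=Q\Op(\Pi)Q$. Put
\[
 \varrho_\Lambda(x):=\tr_{\C^n}\big[(\partial_wl_w)(T_\Lambda)\big](x,x),\qquad
 Z_\Lambda(\sigma):=\int_\Lambda\rho^\sigma\varrho_\Lambda\dd x .
\]
On the right-hand side of \eqref{scales} we use Lemma~\ref{lem:scale} and dominated convergence. With
\eqref{Z0} we obtain
\[
 -Z_\Lambda(\sigma)=Z_0(\sigma)+b_{d-1}(0,\sigma)/\sigma .
\]
This continues $Z_\Lambda$ meromorphically to the interior of $\mathfrak S$. For even $d$, the
coefficients $b_{d-1}(\eps,\sigma)$ of $\Lambda$ and $\Lambda^c$ cancel. Hence \eqref{coeffs} gives
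\begin{equation}\label{zeta}
\begin{aligned}
 \partial_w\cA(w,\Lambda)&=\lim_{\sigma\downarrow0}\sigma Z_\Lambda(\sigma),\\
 \partial_w\big(\cC(w,\Lambda)+\cC(w,\Lambda^c)\big)
 &=\lim_{\sigma\downarrow0}\big(Z_\Lambda(\sigma)+Z_{\Lambda^c}(\sigma)\big)
 \qquad\text{if $d$ is even}.
\end{aligned}
\end{equation}
The left-hand sides do not depend on $\rho$, and the right-hand sides do not depend on $\varphi$.

\emph{Invariance.} The operator $\Op(\Pi)-\frac12$ is a multiple of the principal-value convolution
with $\ba\cdot x/|x|^{d+1}$. It commutes with a unitary action of the M\"obius group, as is well known
in Clifford analysis, see e.g.\ \cite{QR}. For motions and dilations this is clear. The inversion
$x^*:=x/|x|^2$ acts by $u\mapsto|x|^{-d-1}\beta\,(\ba\cdot x)\,u(x^*)$, and the claim follows from
\[
 (\ba\cdot x)\,\ba\cdot(x^*-y^*)\,(\ba\cdot y)=\ba\cdot(y-x),\qquad
 |x^*-y^*|=\frac{|x-y|}{|x||y|}.
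\]
So a M\"obius transformation maps the measure $\varrho_\Lambda\dd x$ to the corresponding measure of
the image domain. It also maps $\rho$ to a weight of the same class. Thus \eqref{zeta} gives the
asserted conformal invariance.

\emph{Vanishing of $\cA$ for even $d$.} We have $\beta T_\Lambda\beta=Q-T_\Lambda$ and
$l_w(1-t)=l_{1/w}(t)$. By \eqref{zeta}, this implies $\cA(w,\Lambda)=\cA(1/w,\Lambda)$. Moreover,
\[
 (1+zP_\varphi)^{-1}=1+(w^{-1}-1)P_{\tilde\varphi},\qquad\tilde\varphi:=\frac{w\varphi}{1+z\varphi},
\]
and $\tilde\varphi$ is again a cut-off. Since $\cA$ is independent of the cut-off, \eqref{det} gives
$\cA(w,\Lambda)=\cA(1/w,\Lambda^c)$. Hence $\cA(w,\Lambda)=\cA(w,\Lambda^c)$. For even $d$,
Remark~\ref{rem:local}(a) forces $\cA=0$.

\emph{The ball.} We use two published results. Let $\mathsf B$ be the closure of
$x_d^{1/2}Dx_d^{1/2}$ on $C_c^\infty(\HH)\otimes\C^n$. The Bisognano--Wichmann theorem \cite{BW}, in
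its one-particle form for the free Dirac field, states that
\[
 T_\HH=(1+\e^{2\pi\mathsf B})^{-1}.
\]
Multiplication by $x_d^{d/2}$ transforms $\mathsf B$ unitarily into the Dirac operator of hyperbolic
space $(\HH,x_d^{-2}\dd x^2)$. The local spectral density of this operator per unit hyperbolic volume
is \cite{CH}
\[
 \frac n{2^d\pi^{d/2}\Gamma(\frac d2)}
 \bigg|\frac{\Gamma(\frac d2+\ii\omega)}{\Gamma(\frac12+\ii\omega)}\bigg|^2\dd\omega,
 \qquad\omega\in\R .
\]
With the duplication formula, this gives $\varrho_\HH=c_wx_d^{-d}$, where
$c_w:=\frac12\pi^{-(d+1)/2}\Gamma(\frac{d+1}2)I_d(\partial_wl_w)$. By M\"obius covariance, the
density of both the unit ball and its complement is $c_w(2/|1-|x|^2|)^d$. We choose
$\rho(x)=|\tanh\log|x||$. Then, for both domains,
\[
 Z(\sigma)=c_w|\mathbb S^{d-1}|\int_0^\infty\frac{\tanh^\sigma r}{\sinh^dr}\dd r
 =I_d(\partial_wl_w)\,
 \frac{\Gamma(\frac{d+1}2)\,\Gamma(\frac{\sigma+1-d}2)}{2\sqrt\pi\;\Gamma(\frac{\sigma+1}2)} .
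\]
For odd $d$, the fraction has the residue $(-1)^{(d-1)/2}/\pi$ at $\sigma=0$. For even $d$, its value
there is $(-1)^{d/2}/2$. We insert this into \eqref{zeta} and integrate in $w$.
\end{proof}

\subsection{The case $d=3$}\label{sec:three}

\begin{lem}\label{lem:three}
If $d=3$, then $\cA(w)$ is given by \eqref{d=3} with $h=l_w$.
\end{lem}

\begin{proof}
Again we may take $w=\e^{2\pi s}$ with $s\in\R$, and now constants may depend on $w$. We expand
$\cA(w)$ in the basis of Remark~\ref{rem:local}(b). The coefficient of $\chi_{\rm E}$ is fixed by the
value for a ball. It agrees with \eqref{d=3}, since
$I_3(h)=2\int\tilde h(\omega)(\omega^2+\frac14)\dd\omega$. To find the other coefficient, we compute
the coefficient $c(\mu)$ of $\int_\Sigma(\lambda_1-\lambda_2)^2$ in $\cC_\mu(w)$ and use \eqref{Cmu}.

\emph{Deforming a flat face.} Fix $0<\mu<\frac12$ and $A=A_{1,\mu}$. Let $\Lambda^0$ be a bounded
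smooth domain which agrees with $\HH$ in the ball of radius $3$ about the origin. Let
$0\ne f\in C_c^\infty(\R^2)$ be supported in the unit disc, with $|f|\le1$. For $0\le\tau\le1$, let
$\Lambda^\tau$ arise from $\Lambda^0$ by replacing $\HH$ with $\Omega_{\tau f}$ in this ball. Put
\[
 f^{x,t}(u):=t^{-1}\big(f(x+tu)-f(x)\big),\qquad
 \mathfrak p(x,t,\tau):=\tr_{\C^n}K_{\tau f^{x,t}}(0,0).
\]
We have $|\partial_t^jf^{x,t}(u)|\le C|u|^{j+1}$, and for fixed $\mu$ the kernels $G_\Omega$ decay
rapidly. So \eqref{var} applies to these variations, too, and $\mathfrak p$ is smooth in $(t,\tau)$,
including at $t=0$. By \eqref{shape} and \eqref{GG},
\[
 \partial_\tau\Phi(w;A,\Lambda^\tau_L)
 =-L^3\int f(x)\big(\mathfrak p(x,1/L,\tau)-\mathfrak v\big)\dd x+O(1/L),
\]
uniformly in $\tau$. We integrate in $\tau$, expand in $1/L$ and compare the constant terms. This
gives
\begin{equation}\label{compare}
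 \cC_\mu(w,\Lambda^\tau)-\cC_\mu(w,\Lambda^0)
 =-\frac16\int_0^\tau\!\!\int f(x)\,\partial_t^3\mathfrak p(x,0,\tau')\dd x\dd\tau' .
\end{equation}
The topology does not change and $\int\det\nabla^2f=0$. So the left-hand side is
$c(\mu)\tau^2\int(\Delta f)^2+O(\tau^3)$.

On the right-hand side, $\mathfrak p(x,t,0)$ is constant. By \eqref{var},
$\partial_\tau\mathfrak p(x,t,0)=\int f^{x,t}(u)\|K(u)\|_2^2\dd u$, where $\|\cdot\|_2$ is the
Hilbert--Schmidt norm of matrices. The function $\|K\|_2$ is radial, and the average of
$(e\cdot\nabla)^4$ over unit vectors $e\in\R^2$ is $\frac38\Delta^2$. The coefficient of $t^3$ in
$\partial_\tau\mathfrak p(x,t,0)$ is therefore $\frac1{64}\Delta^2f(x)\int|u|^4\|K(u)\|_2^2\dd u$.
Comparing the terms of order $\tau^2$ in \eqref{compare}, we find
\begin{equation}\label{cmu}
 c(\mu)=-\frac1{128}\int_{\R^2}|u|^4\|K(u)\|_2^2\dd u
 =-\frac1{512\pi^2}\int_{\R^2}\|\Delta\hat K(k)\|_2^2\dd k .
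\end{equation}

\emph{The limit $\mu\to0$.} By \eqref{Khat} and \eqref{pq}, $\|\Delta\hat K\|_2\le C/(|k|+\mu)$. So
the disc $|k|\le2\mu$ contributes $O(1)$ to \eqref{cmu}. For $r:=|k|\ge2\mu$, the function $\hat K$
does not depend on $\mu$, and $\ell=\ell_0(|\xi|)$ with $\ell_0:=\log(1+z\varphi)$. There,
$\Delta p=O(\log(2/r))$ and $q=\pi^{-1}\int_0^\infty\ell_0(r\cosh y)\dd y$. Put
$\ell_j:=(r\partial_r)^j\ell_0$. For $j\ge1$, dominated convergence gives
\[
 (r\partial_r)^jq=\frac1\pi\int_0^\infty\frac{\ell_j(|\xi|)}{|\xi|}\dd\xi_d
 \;\longrightarrow\;-\frac{\ell_{j-1}(0)}\pi\qquad\text{as }r\to0 .
\]
The limit is $-2s$ for $j=1$ and $0$ for $j=2$. For a radial matrix function $u$ we have
\[
 \Delta(u\,\ba'\cdot k)=r^{-2}\big[(r\partial_r)^2u+2r\partial_ru\big]\ba'\cdot k .
\]
With $n=4$, \eqref{Khat} thus yields
\[
 r^2\|\Delta\hat K\|_2^2\;\longrightarrow\;\tfrac14\,\|-4s^2+4\ii s\alpha_d\|_2^2=16s^2(1+s^2).
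\]
Hence $c(\mu)/\log(1/\mu)\to-s^2(1+s^2)/(16\pi)$. By \eqref{Cmu}, this limit is the coefficient of
$\int_\Sigma(\lambda_1-\lambda_2)^2$ in $\cA(w)$.

It remains to compare with \eqref{d=3}. Let $\mathsf t(\omega):=(1+\e^{2\pi\omega})^{-1}$. Then
$\partial_s\tilde l_w(\omega)=2\pi(\mathsf t(\omega-s)-\mathsf t(\omega))$, and $-\mathsf t'$ is an
even probability density with variance $\frac1{12}$. Integration by parts gives
\[
 \partial_s\int_\R\tilde l_w(\omega)\Big(\omega^2+\frac1{12}\Big)\dd\omega
 =2\pi\Big(\frac{s^3}3+\frac s6\Big).
\]
So the integral equals $\frac\pi6s^2(1+s^2)$. Multiplied by $-3/(8\pi^2)$, this is the coefficient
found above.
\end{proof}

\subsection{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $0<\vartheta<\min\{\theta,\pi/2\}$. For $\zeta\in\partial\LL_\vartheta$, the point $w=1-1/\zeta$
lies in a fixed sector. Let $C'$ be an exponent of $W$ for which Lemma~\ref{lem:fixed} holds in this
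sector. We write $h=h^\flat+h^\sharp$ according to Assumption~\ref{ass}, with $m>C'+1$. By Cauchy's
estimates, $W^{C'}(h^\sharp)'$ is bounded on $\partial\LL_\vartheta$.

The function $h^\flat$ is holomorphic in the disc $|\zeta-\frac12|<1$, slit along $]-\frac12,0]$ and
$[1,\frac32[$. Let $\mathcal G$ be the boundary of the slit disc, with both sides of each slit. The
derivative of $h^\flat$ extends continuously to $\mathcal G\setminus\{0,1\}$ and is
$O(|\zeta(1-\zeta)|^{2\gamma-1})$ for some $\gamma>0$. The bound in Lemma~\ref{lem:rep}(a) allows us
to deform the contour in \eqref{contour} to $\mathcal G$ for this part of $h$. Thus
$S(h,\Lambda,L)=\mathcal I[\Phi(\cdot,L)]$, where
\[
 \mathcal I[F]:=-\frac1{2\pi\ii}\int_{\mathcal G}(h^\flat)'(\zeta)F(1-1/\zeta)\dd\zeta
 -\frac1{2\pi\ii}\int_{\partial\LL_\vartheta}(h^\sharp)'(\zeta)F(1-1/\zeta)\dd\zeta .
\]
We insert \eqref{fixed}. On $\partial\LL_\vartheta$ we use Lemma~\ref{lem:fixed}. We also use it on
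the circle, where $w$ stays in a compact subset of a sector. On the slits we have $w>0$, and we use
Lemma~\ref{lem:edge}. All integrals converge absolutely, and we obtain \eqref{expansion} with
\[
 B_j(h,\Lambda)=\mathcal I[B_j],\qquad\cA(h,\Lambda)=\mathcal I[\cA],\qquad
 \cC(h,\Lambda)=\mathcal I[\cC].
\]

The spaces $\cL_j$ are finite-dimensional, and $\mathcal I$ is linear and depends neither on
$\Lambda$ nor on $\varphi$. So the statements on locality, independence of the cut-off, conformal
invariance and vanishing carry over from Lemmas~\ref{lem:fixed} and~\ref{lem:conf}. Finally,
Cauchy's formula gives $\mathcal I[w\mapsto l_w(t)]=h(t)$ for $0<t<1$. In a sector,
$|l_w(t)|\le C\min\{\log W,\,W^Ct(1-t)\}$. Hence $|\tilde l_w(\omega)|\le CW^\gamma\e^{-c|\omega|}$,
and $\mathcal I$ may be interchanged with the integrals over $\omega$ in Lemmas~\ref{lem:conf}
and~\ref{lem:three}. This gives the values for balls in (b) and (c), as well as \eqref{d=3}.
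\end{proof}

\end{document}
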